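# A Stable Semi-Metric and Mass Transport Approach to the Spectral Type of Quantum Percolation on Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article determines the spectral type of the adjacency operator of a unimodular Galton–Watson tree with leaves. The class contains the local limit of the Erdős–Rényi graph $G(n,c/n)$ and the bond percolation clusters of regular trees. For all values of the parameters, we prove that there is almost surely *no singular continuous spectrum*. On a deterministic set of energies the spectrum is absolutely continuous, apart from algebraic eigenvalues, and off this set it is pure point. The resolvent solves a fixed point equation that is $1$-Lipschitz for a scale-invariant *stable semi-metric*. This invariance lets us attach a finite set of vertices to each singular energy, and mass transport then shows that such energies are eigenvalues.

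## 1. Introduction

Quantum percolation asks whether the adjacency operator $A$ of a random cluster has localized or extended states. On a rooted tree, the question is governed by the diagonal resolvent entries $\Gamma_v(z)$ of the subtrees, which solve

$$\Gamma_v(z)=-\Big(z+\sum_{w\text{ child of }v}\Gamma_w(z)\Big)^{-1},\qquad \operatorname{Im}z>0.\tag{1}$$

Work on Galton–Watson trees has addressed (i) the *averaged* spectral measure, through its atoms [Sal20], its continuous part [BSV17] and its behavior at zero [CS21], and (ii) the *random operator itself*, which has absolutely continuous spectrum when the tree is nearly regular [Kel12, Bor15] or has large mean degree [AB23]. See also [BO26] for recent work on regular trees.

These results exhibit a spectral type in a range of parameters. To our knowledge, it has remained open whether localized and extended states are the only two possibilities. For the Anderson model on a regular tree, the criteria of [AW13] leave out the critical energies, and a singular continuous phase has been proposed for a related model [AZ26]. We settle the question for trees with leaves. Our contributions are the following.

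First, we exclude singular continuous spectrum at all energies, including those of a possible transition. The argument is not perturbative and does not require locating the transition.

Second, we exploit a scale invariance similar to one used by Louart and Couillet [LC20], from whom we take the term *stable semi-metric*. They study a resolvent fixed point from robust statistics with the semi-metric $|x-y|/\sqrt{xy}$, which is invariant under scaling and inversion and behaves well under sums. This allows them to rescale an unknown of uncontrolled size before applying probabilistic estimates. Equation (1) has the same structure for the half-plane version of the semi-metric, which goes back to [FHS07]. Here the uncontrolled unknown is $\operatorname{Im}\Gamma$. We rescale it by one of its quantiles, a device also used in [AW13], and obtain a decay property of generalized eigenfunctions.

Third, we supply a substitute for the spectral averaging of [SW86, JL00]. The classical version needs a potential with a density, whereas percolation is discrete. We average over whole branches instead.

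## 2. Main Result

We write $\mathbb H$ for the upper half-plane and $\mathbb A$ for the algebraic numbers. The spectral measure of $A$ at a vertex $x$ is $\mu_x$, and $G_x(z)=\int(\lambda-z)^{-1}\mu_x(d\lambda)$. Our hypotheses concern a law $(p^*_k)_{k\ge0}$ on the integers and its size-biased shift $p_k=(k+1)p^*_{k+1}/\sum_jjp^*_j$:

- the mean offspring $c=\sum_kkp_k$ is finite and $c>1$;
- there are leaves, that is, $p_0>0$.

In the unimodular tree $\mathbf T$, the root $o$ has offspring law $(p^*_k)$ and all other vertices have offspring law $(p_k)$. Poisson laws give the limit of $G(n,c/n)$, and binomial laws give percolation on a regular tree. If $c\le1$ the tree is finite and there is nothing to prove.

Let $\Gamma$ be the value of (1) at the root of a Galton–Watson tree $T$ with offspring law $(p_k)$. Define the deterministic set

$$\Sigma=\big\{E\in\mathbb R:\ \mathbb P\big(\Gamma(E+i0)\text{ exists and lies in }\mathbb H\big)>0\big\}.$$

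**Theorem 2.1.** *Almost surely, the adjacency operator of $\mathbf T$ has no singular continuous spectrum. Moreover, almost surely on the event that $\mathbf T$ is infinite, for every vertex $x$:*

1. *the restriction of $\mu_x$ to $\mathbb R\setminus\Sigma$ is purely atomic;*
2. *the restriction of $\mu_x$ to $\Sigma\setminus\mathbb A$ is equivalent to Lebesgue measure on $\Sigma$.*

In particular, on any interval, absence of absolutely continuous spectrum is equivalent to completeness of the eigenvectors. The exception $\mathbb A$ is needed, because finite subtrees create eigenvalues [Sal20]. The standard results that we quote are stated in Appendix A.

## 3. Preliminaries for the study of the resolvent

In this section we work on $T$, with subtrees $T_v$ and $z=E+i\eta\in\mathbb H$. We set $Y_v=z+\sum_w\Gamma_w=-1/\Gamma_v$ and omit the index at the root. We write $\varphi$ for the generating function of $(p_k)$, $\vartheta$ for the survival probability, and $\mathbb P^\infty$ for the law conditioned on survival.

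Fix $k_0\ge2$ with $p_{k_0}>0$. A *star* is a root with $k_0$ leaves. Fix also a compact set $K\subset\mathbb R\setminus\mathbb A$, and let $\mathcal K=K+i(0,1]$. Constants may depend on $K$ but not on $z\in\mathcal K$.

### 3.1. The stable semi-metric

For $w,w'\in\mathbb H$, let

$$d_s(w,w')=\frac{|w-w'|}{\sqrt{\operatorname{Im}w\operatorname{Im}w'}},\qquad J_a(w)=-\frac1{a+w}.$$

The semi-metric $d_s$ is invariant under $w\mapsto-1/w$ and under dilations. An *antichain* is a set of vertices none of which descends from another. For $y\ne o$, put $\psi_z(y)=\prod_v\Gamma_v(z)$, the product being over the strict ancestors of $y$.

**Lemma 3.1.** *(a) For every finite antichain $\mathfrak a\not\ni o$,*

$$\sum_{y\in\mathfrak a}|\psi_z(y)|^2\operatorname{Im}\Gamma_y\le\operatorname{Im}\Gamma.\tag{2}$$

*(b) If $|a_n|\le R$ and $\operatorname{Im}a_n\ge\eta$, the sets $J_{a_1}\circ\dots\circ J_{a_n}(\mathbb H)$ shrink to a point of $\mathbb H$.*

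*Proof.* For (a), iterate the identity

$$\operatorname{Im}\Gamma_v=|\Gamma_v|^2\Big(\eta+\sum_w\operatorname{Im}\Gamma_w\Big).\tag{3}$$

For (b), two steps send $\mathbb H$ into the invariant compact set $\{|w|\le1/\eta,\ \operatorname{Im}w\ge\eta(R+1/\eta)^{-2}\}$. On this set,

$$d_s(J_aw,J_aw')=d_s(a+w,a+w')\le\frac{d_s(w,w')}{1+\eta^2}.\qquad\square$$

Inequality (2) says that the local $d_s$-Lipschitz constants of the maps $\Gamma_y\mapsto\Gamma$ sum to at most one.

For a finite tree $\mathfrak t$, the function $\Gamma_{\mathfrak t}$ is a nonzero element of $\mathbb Q(z)$. It is therefore finite and nonzero at transcendental energies. The next lemma is proved in Appendix B.

**Lemma 3.2.** *For each $j\ge1$ there are $2^j$ finite trees with distinct functions $\Gamma_{\mathfrak t}$, each of probability at least $e^{-Cj}$.*

### 3.2. Tightness at transcendental energies

**Proposition 3.3.** $\sup_{z\in\mathcal K}\mathbb P(|\Gamma(z)|>R)\to0$ *as $R\to\infty$.*

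*Proof.* **A limiting equation.** Suppose the claim fails. Then along some $z_n=E_n+i\eta_n\in\mathcal K$, the law of $\Gamma$ converges on the Riemann sphere $\hat{\mathbb C}$ to a law with mass $\bar p>0$ at $\infty$. Since $|\Gamma|\le1/\eta$, we have $\eta_n\to0$, and we may assume $E_n\to E\in K$. Take $\varepsilon_n\to0$ so slowly that $\mathbb P(|Y|<\varepsilon_n)\to\bar p$.

Let $N$ be the number of children of the root. Since

$$\mathbb P(\mathrm{Bin}(N,s)\ge2)\le\mathbb E\min(Ns,N^2s^2)=o(s),$$

we can fix $s\in(0,\bar p)$ for which this probability is less than $s$. Let $y_n\in[\eta_n,\varepsilon_n]$ be the least $y$ with $\mathbb P(|Y|<\varepsilon_n,\operatorname{Im}Y\le y)\ge s$. Attach to each vertex the triple

$$(\Gamma,U,V)=(\Gamma,\ \operatorname{Im}\Gamma/y_n,\ \operatorname{Im}Y/y_n)\in\hat{\mathbb C}\times[0,\infty]^2 .$$

Along a subsequence, $\eta_n/y_n\to\theta\le1$, and the joint law of $N$ and of the triples of the root and its children converges. In the limit, given $N$, the children's triples are independent with the law of the root's triple. Moreover:

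- $V=\theta+\sum_iU_i$;
- $\Gamma=J_E(\sum_i\Gamma_i)$ if all $\Gamma_i$ are finite, and $\Gamma=0$ if exactly one is infinite;
- $U=|\Gamma|^2V$ if $\Gamma\notin\{0,\infty\}$, and $V=0$ if $\Gamma=\infty$ and $U<\infty$;
- $\mathbb P(\Gamma=\infty,V\le1)\ge s\ge\mathbb P(\Gamma=\infty,V<1)$.

Call a triple *regular* if $\Gamma\ne\infty$ and $U<\infty$. Then $\Gamma$ is real, because $y_n\to0$. Let $m$ be the law of $\Gamma$ restricted to regular triples, and let $p_\infty=\mathbb P(\Gamma=\infty,V<\infty)\ge s$.

The event $\{\Gamma\ne0,V<\infty\}$ occurs when all children are regular. Otherwise it requires two children with $\Gamma_i=\infty$ and $V_i=0$. Hence

$$m+p_\infty\delta_\infty=\Phi(m)+m(\{0\})\delta_0+\zeta,\qquad\Phi(m)=(J_E)_*\sum_kp_km^{*k},$$

where $\zeta$ is a positive measure of total mass $|\zeta|<s$.

**Removing the finite trees.** Iterate $m'\mapsto\Phi(m')+m(\{0\})\delta_0$ starting from the zero measure. The iterates are carried by $0$ and the values $\Gamma_{\mathfrak t}(E)$ of finite trees, so they do not charge $\infty$. They increase to a fixed point $m_0\le m$, which dominates the law of $\Gamma_T(E)$ restricted to finite $T$. Put $\rho=m-m_0$. Subtracting the two equations gives

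$$\rho+p_\infty\delta_\infty=(J_E)_*(\kappa*\rho)+\zeta,\qquad\kappa=\sum_kp_k\sum_{j<k}m^{*j}*m_0^{*(k-1-j)}.\tag{4}$$

Comparing masses, $|\rho|+p_\infty=|\kappa||\rho|+|\zeta|$. Since $p_\infty>|\zeta|$, we get $|\rho|>0$ and $|\kappa|>1$.

**Counting atoms.** For a finite measure $\xi$ on $\mathbb R$, let $\tau_\xi(n)$ be the infimum of $\xi(\mathbb R\setminus S)$ over sets $S$ of at most $n$ points. Clearly $\tau_{\xi*\xi'}\ge|\xi'|\tau_\xi$. As $J_E$ is injective, (4) gives

$$\tau_\rho(n)\ge\tau_{\kappa*\rho}(n+1)\ge\max\big(|\kappa|\,\tau_\rho(n+1),\ |\rho|\,\tau_\kappa(n+1)\big).$$

Thus $\tau_\rho(n)\le|\rho||\kappa|^{-n}$, and then $\tau_\kappa(n+1)\le|\kappa|^{-n}$.

On the other hand, $\kappa\ge p_{k_0}m_0^{*(k_0-1)}$. Distinct elements of $\mathbb Q(z)$ take distinct values at $E$, so Lemma 3.2 gives $\tau_\kappa(2^j-1)\ge e^{-C'j}$. For large $j$ this is a contradiction. $\square$

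### 3.3. Decay of the Fourier transform

Let $\nu=\nu_z$ be the law of $\Gamma(z)$. We compare it with the law of a random continued fraction with bounded entries. The comparison is a truncated version of the size-biasing of [LPP95]. Let $\chi(x,y)=|x-y|(1+|x|^2)^{-1/2}(1+|y|^2)^{-1/2}$ be the chordal distance.

**Lemma 3.4.** *There are constants $R,C$ and, for each $z\in\mathcal K$, a law $\sigma$ on $\{|a|\le R,\operatorname{Im}a\ge\eta\}$ with the following properties. Let $a_1,a_2,\dots$ be independent with law $\sigma$, let $g_n=J_{a_1}\circ\dots\circ J_{a_n}$, and let $\tilde\nu$ be the law of the limit point of $g_n(\mathbb H)$. Then:*

1. *$\tilde\nu=\varrho\nu$ with $\int\varrho^2d\nu\le C$;*
2. *the $\tilde\nu$-mass of a chordal ball of radius $r$ tends to $0$ with $r$, uniformly in its center and in $z$.*

*Proof.* Call a vertex *open* if its parent has at most $R_0$ children and all its siblings have $|\Gamma|\le R_0$. This does not depend on its own subtree. Let $b$ be the mean number of open children of the root. By Proposition 3.3, a large $R_0$ gives $b\ge b_0>1$ on $\mathcal K$. We also take $R_0$ larger than $k_0$ and than the values of $|\Gamma|$ for a leaf and a star. Define

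$$\int f\,d\sigma=b^{-1}\,\mathbb E\sum_{w\text{ open child of }o}f(Y-\Gamma_w).$$

Let $b^nW_n$ be the number of paths of $n$ open vertices descending from the root. By the branching property, $\mathbb E[W_nf(\Gamma)]=\mathbb Ef(g_n(\Gamma'))$, where $\Gamma'\sim\nu$ is independent of $g_n$. For bounded continuous $f$, this tends to $\int fd\tilde\nu$ by Lemma 3.1(b).

Classify pairs of paths by the depth $j$ at which they separate. At that vertex keep only the bound on the number of children. This gives

$$\mathbb EW_n^2\le b^{-n}+R_0^2\sum_{j<n}b^{-j-2}\le C.$$

Hence $|\int fd\tilde\nu|\le\sqrt C\|f\|_{L^2(\nu)}$, which proves 1.

For 2 we follow Furstenberg [Fur63]. If it fails, some weak limit $(\sigma,\tilde\nu)$ satisfies $\tilde\nu=\int(J_a)_*\tilde\nu\,\sigma(da)$ on $\hat{\mathbb C}$, and $\tilde\nu$ has an atom. Its heaviest atoms form a finite set, which is invariant under $J_a$ for every atom $a$ of $\sigma$.

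The limit $\sigma$ has two distinct atoms $a,a'$. They come from $k_0-1$ siblings that are all leaves, or all leaves but one star. The finite set is then invariant under the translation $J_a^{-1}J_{a'}$, so it equals $\{\infty\}$. This contradicts $J_a(\infty)=0$. $\square$

Given $L>1$, call a measure $\rho$ *$\delta$-split* if it dominates the average of the two marginals of a measure of mass $1/2$ carried by $\{\delta/L\le|x-x'|\le\delta\}$. This is a Bernoulli decomposition in the sense of [AGKW09]. We obtain it by stopping a matrix product at a given norm, as in [Li18].

**Lemma 3.5.** *There are $\kappa_0>0$ and $L>1$ such that, for every $r>0$, there is $\delta_0>0$ with the following property. For $z\in\mathcal K$, the law $\nu$ is a mixture of probability measures $\rho_\omega$ on $\mathbb H$, indexed by a random label $\omega$, such that:*

1. *two independent samples of $\rho_\omega$ are more than $r$ apart with probability at most $r$;*
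2. *with probability at least $\kappa_0$, the measure $\rho_\omega$ is $\delta$-split for every $\delta\le\delta_0$.*

*Proof.* View $J_a$ as a matrix of $SL_2(\mathbb C)$, of norm at most $1+R$. For $g\in SL_2(\mathbb C)$, the singular value decomposition provides a point $x_g$ such that

$$\|g\|^{-2}\chi(x,y)\le\chi(gx,gy)\le\frac{\|g\|^{-2}}{\chi(x,x_g)\chi(y,x_g)}.\tag{5}$$

The first inequality and Lemma 3.1(b) imply $\|g_n\|\to\infty$.

By Proposition 3.3 and Lemma 3.4, there is $H\ge1$ such that $\Omega=\{w\in\mathbb H:\varrho(w)\le H,\ |w|\le H\}$ has $\tilde\nu(\Omega^c)\le1/16$. Then $\nu\ge H^{-1}\tilde\nu|_\Omega$. Fix $r_0<1$ such that chordal balls of radius $r_0$ have $\tilde\nu$-mass at most $1/100$. Set $\Lambda=(1+H^2)r_0^{-2}$ and $L=(1+R)^2\Lambda/r_0$.

Call $g$ *good* if $g_*\tilde\nu(\Omega^c)\le1/8$. We claim that $(g_*\tilde\nu)|_\Omega$ is then $\delta$-split for all $\delta\le\|g\|^{-2}$. Let $h$ be the first of the products $gg_n$ with $\|h\|^2\ge\Lambda/\delta$, so that $\|h\|^2\le(1+R)^2\Lambda/\delta$. Let $X,X'\sim\tilde\nu$ be independent of each other and of $h$. Both $hX$ and $hX'$ have law $g_*\tilde\nu$. With probability at least $1-\frac14-\frac3{100}$, they both lie in $\Omega$ and the points $X,X',x_h$ are pairwise $r_0$-separated. On this event (5) gives $\delta/L\le|hX-hX'|\le\delta$, which proves the claim.

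Now take $r'<1$, and let $g$ be the first $g_n$ with $\|g\|^2\ge r'^{-3}$. Since $\tilde\nu=\mathbb E[g_*\tilde\nu]$, this $g$ is good with probability at least $1/2$, and

$$\nu\ge H^{-1}\,\mathbb E\big[(g_*\tilde\nu)|_\Omega\,;\ g\text{ good}\big].$$

Take as components the normalized measures $(g_*\tilde\nu)|_\Omega$, and write the remainder as a mixture of Dirac masses. Property 2 holds with $\kappa_0=7/(16H)$ and $\delta_0=r'^3(1+R)^{-2}$. By (5), $\chi(gX,gX')\le r'$ unless $X$ or $X'$ is within $r'$ of $x_g$. So property 1 follows from Lemma 3.4 for small $r'$. $\square$

**Proposition 3.6.** $\sup_{z\in\mathcal K}|\mathbb E^\infty e^{it\Gamma(z)}|\to0$ *as $t\to+\infty$.*

*Proof.* Condition on the first $n$ generations being a given tree $\mathfrak t$, with $Z\ge1$ vertices at depth $n$. Then $\Gamma=F(\Gamma_1,\dots,\Gamma_Z)$, where the $\Gamma_j$ are independent with law $\nu$ and $F$ is computed by (1). We show that

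$$\limsup_{t\to\infty}\ \sup_{z\in\mathcal K}|\mathbb Ee^{itF}|\le(1-\kappa_2)^Z,\tag{6}$$

with $\kappa_2>0$ independent of $\mathfrak t$.

Fix $\varepsilon>0$. Call $x\in\mathbb H^Z$ *nice* if the values that it produces at all vertices of $\mathfrak t$ have modulus at most $R_1$. By Proposition 3.3, we can choose $R_1$ so that nice points have $\nu^{\otimes Z}$-mass at least $1-\varepsilon$.

The derivative $\partial_jF$ is the product of $\Gamma_v^2$ over the strict ancestors of the $j$-th vertex. By compactness there are $r_1,C_1$ such that, on the polydisc of radius $r_1$ about any nice point:

- $F$ is holomorphic, with second derivatives bounded by $C_1$;
- each $|\partial_jF|$ lies in $[1/C_1,C_1]$ and varies by at most a factor $2$.

Apply Lemma 3.5 with $r=\min(r_1/2,\varepsilon/Z)$. Draw independent labels $\omega_j$ and auxiliary samples $x_j\sim\rho_{\omega_j}$. If $x$ is nice, put $\delta_j=(2t|\partial_jF(x)|)^{-1}$, which is at most $\delta_0$ for large $t$.

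Now draw $\Gamma_j\sim\rho_{\omega_j}$ in the form $m_j+\epsilon_jd_j$, with independent fair signs $\epsilon_j$. When $x$ is nice and $\omega_j$ has property 2, with probability $1/2$ we take $m_j\pm d_j$ to be a pair from the $\delta_j$-splitting. In all other cases $d_j=0$. Let $I=\{j:d_j\ne0\}$.

For large $t$, the event that $x$ is nice and all $|m_j-x_j|<3r_1/4$ has probability at least $1-2\varepsilon$. It does not involve the signs. On this event,

$$tF(\Gamma_1,\dots,\Gamma_Z)=tF(m)+\sum_{j\in I}\epsilon_jw_j+O(1/t),\qquad w_j=td_j\partial_jF(m),$$

and $1/(8L)\le|w_j|\le1/2$ for $j\in I$. The left side lies in $\mathbb H$ for every choice of signs. Therefore $t\operatorname{Im}F(m)\ge\sum_j|\operatorname{Im}w_j|-O(1/t)$. Averaging over the signs,

$$|\mathbb E_\epsilon e^{itF}|\le\prod_{j\in I}e^{-|\operatorname{Im}w_j|}|\cos w_j|+O(1/t)\le(1-\kappa_1)^{|I|}+O(1/t).$$

Here $\kappa_1>0$ depends only on $L$, because $e^{-|\operatorname{Im}w|}|\cos w|<1$ for $w\notin\pi\mathbb Z$. Averaging over the rest and letting $\varepsilon\to0$ gives (6) with $\kappa_2=\kappa_0\kappa_1/2$.

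Let $Z_n$ be the size of generation $n$. Summing (6) over $\mathfrak t$,

$$\limsup_{t\to\infty}\sup_z\big|\mathbb E[e^{it\Gamma};T\text{ infinite}]\big|\le\mathbb E[(1-\kappa_2)^{Z_n};Z_n\ge1]+\mathbb P(Z_n\ge1,\ T\text{ finite}).$$

Both terms tend to $0$ as $n\to\infty$. $\square$

### 3.4. Spectral averaging over branches

Call a vertex *infinite* if its subtree is infinite, and a *fork* if it has at least two infinite children. Let $\mathbb P^f$ be the law of $T$ given that its root is a fork. Almost surely, an infinite tree has a first fork $u$. Removing $T_u$ leaves a finite, possibly empty, *stem* $S$, in which we mark the parent of $u$. Under $\mathbb P^\infty$, the stem and $T_u$ are independent, and $T_u\sim\mathbb P^f$.

Let $P_w(x)=\pi^{-1}\operatorname{Im}w/|x-w|^2$ be the Poisson kernel. It satisfies

$$P_w*P_{w'}=P_{w+w'},\qquad\int e^{itx}P_w(x)\,dx=e^{itw}\quad(t\ge0),\qquad\|(x-\operatorname{Re}w)P_w\|_2^2=\frac{\operatorname{Im}w}{2\pi}.$$

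For an event $\mathcal D$, let $g_{\mathcal D}=\mathbb E^f[P_Y;\mathcal D]$. Let $f_{S,\mathcal D}=\mathbb E^f[P_{\Gamma^S};\mathcal D]$, where $\Gamma^S$ is the value at the root once the stem $S$ is placed above the tree. The weighted norms below are a real-space form of those in [Kle98]. The next lemma is proved in Appendix B.

**Lemma 3.7.** *For each $M$ there are $C,\eta_0>0$ such that, if $z\in\mathcal K$, $\eta\le\eta_0$ and $|S|\le M$, there is $x_S\in[-C,C]$ with*

$$\|f_{S,\mathcal D}\|_2\le C\big(\|(1+|x|)g_{\mathcal D}\|_2+1\big),\qquad\|(x-x_S)f_{S,\mathcal D}\|_2\le C\big(\|g_{\mathcal D}\|_2+1\big)$$

*for every event $\mathcal D$.*

**Proposition 3.8.** *Let $h$ be the Stieltjes transform of a fixed finite measure, and let $\mu^h$ be the random measure with Stieltjes transform $-1/(Y+h)$. Then $\mathbb E^f\mu^h(B\setminus\mathbb A)=0$ for every Lebesgue-null Borel set $B$.*

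*Proof.* **Two likely events.** Under $\mathbb P^f$, the root has $D\ge2$ infinite children. Their subtrees consist of stems $S_i$ and fork trees $T_i'$. Call the tree *tame* if $D$, the $|S_i|$ and the total size of the finite subtrees at the root are all at most $M$. Starting from sure events $\mathcal A_0$ and $\mathcal B_0$, define the decreasing sequences

$$\mathcal A_{n+1}=\{\text{tame, and some }T'_i\in\mathcal B_n\},\qquad\mathcal B_{n+1}=\mathcal A_{n+1}\cap\{\text{all }T'_i\in\mathcal A_n\}.$$

Let $\varepsilon_M\to0$ be the probability of not being tame. Then

$$\mathbb P^f(\mathcal A_{n+1}^c)\le\varepsilon_M+\mathbb P^f(\mathcal B_n^c)^2,\qquad\mathbb P^f(\mathcal B_n^c)\le(1+\mathbb E^fD)\,\mathbb P^f(\mathcal A_n^c).$$

For large $M$, induction gives $\mathbb P^f(\mathcal A_n^c)\le2\varepsilon_M$. The limits $\mathcal A,\mathcal B$ thus have probability tending to $1$ with $M$. They satisfy the same two relations without indices, and they do not depend on $z$.

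**A closed estimate.** Let $z\in\mathcal K$ with $\eta\le\eta_0$. Put $\alpha=\|g_{\mathcal A}\|_2$ and $\beta=\|(1+|x|)g_{\mathcal B}\|_2$. Both are finite, since $\eta>0$ and $Y$ is bounded on tame trees. Let

$$f_\infty=\mathbb E^\infty P_\Gamma,\qquad f=\mathbb E^\infty[P_\Gamma;\ |S|\le M,\ T_u\in\mathcal B].$$

Lemma 3.7 gives $\|f\|_2\le C(\beta+1)$.

On $\mathcal A$, one infinite child satisfies the event defining $f$, and there is another infinite child. Dropping the other constraints except $D\le M$, we bound $g_{\mathcal A}$ by the convolution of $f*f_\infty$ with a measure of mass at most $M$. By Proposition 3.6 and Plancherel's formula, for every $\varepsilon>0$,

$$\alpha\le M\|f*f_\infty\|_2\le\varepsilon(\beta+1)+C_\varepsilon.\tag{7}$$

To bound $\beta$, condition on $D$, the stems and the finite subtrees. Then $P_Y=P_{w_0}*P_{\Gamma_1}*\dots*P_{\Gamma_D}$, where $w_0$ is $z$ plus the values of the finite subtrees. On tame trees $w_0$ is bounded. For $x=x_0+\dots+x_D$ we therefore have

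$$1+|x|\le C+|x_0-\operatorname{Re}w_0|+\sum_{i=1}^D|x_i-x_{S_i}|.$$

The first term contributes at most $C\alpha$, since $\mathcal B\subset\mathcal A$. The second contributes at most $C$. In the $i$-th term of the sum, we keep only the constraint $T_i'\in\mathcal A$ and apply Lemma 3.7 and Young's inequality. Altogether $\beta\le C(\alpha+1)$. With (7) and a small $\varepsilon$, this bounds $\alpha$, $\beta$ and $\|f\|_2$ uniformly in $z$.

**Conclusion.** Let $\mathcal G$ be the event that $D\le M$ and two infinite children satisfy the event defining $f$. Then

$$\mathbb E^f\Big[\operatorname{Im}\frac{-1}{Y+h};\mathcal G\Big]=\pi\,\mathbb E^f[P_{Y+h}(0);\mathcal G]\le\pi M^2\|f\|_2^2\le C.$$

Hence $\mathbb E^f[\mu^h([E-\eta,E+\eta]);\mathcal G]\le2C\eta$ for $E\in K$ and $\eta\le\eta_0$. If $K\subset B\setminus\mathbb A$, covering $K$ by intervals of small total length gives $\mathbb E^f[\mu^h(K);\mathcal G]=0$. Let $M\to\infty$, so that $\mathbb P^f(\mathcal G)\to1$, and conclude by inner regularity. $\square$

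## 4. Localization of the singular spectrum

### 4.1. Setting and strategy of the proof

We first show that an energy drawn from the spectral measure is typical for each branch. We then prove a decay property at typical energies. Finally we use this decay to give each singular energy a finite center.

When $\mathbf T$ is infinite, $u$ denotes its first fork, possibly the root. The following lemma is proved in Appendix B.

**Lemma 4.1.** *Let $B\subset\mathbb R\setminus\mathbb A$ be Borel, and let $\mathcal O=\{x:\mu_x(B)=0\}$.*

1. *A finite set whose outer boundary lies in $\mathcal O$ lies in $\mathcal O$.*
2. *If $x$ and all but one of its neighbors lie in $\mathcal O$, so does the last neighbor.*

Applying part 1 to the stem gives

$$\mu_o\ll\mu_u\quad\text{on }\mathbb R\setminus\mathbb A.\tag{8}$$

**Lemma 4.2.** *Let $\mathcal N$ be a Borel set of pairs (energy, rooted tree) whose section $\mathcal N(T)$ is almost surely Lebesgue-null. Almost surely on survival, $\mu_u(\mathcal N(\mathbf T_x)\setminus\mathbb A)=0$ for every infinite child $x$ of $u$.*

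*Proof.* Label the vertices by their genealogy, and fix incomparable labels $x,v$. Condition on the tree outside $\mathbf T_v$. This determines $B=\mathcal N(\mathbf T_x)\setminus\mathbb A$ and the function $h$ in $G_v=-1/(Y_v+h)$. By Proposition 3.8, almost surely $\mu_v(B)=0$ if $v$ is a fork. This holds for all such pairs of labels at once.

Now let $x'\ne x$ be another infinite child of $u$, and let $v$ be the first fork of $\mathbf T_{x'}$. All forks of $\mathbf T_v$ lie in $\mathcal O$, and they cut $\mathbf T_v$ into finite pieces. So $\mathbf T_v\subset\mathcal O$ by Lemma 4.1(1). By Lemma 4.1(2), the parent of $v$ lies in $\mathcal O$. If this parent is not $u$, its other subtrees are finite and also lie in $\mathcal O$. Climbing in this way, we reach $u$. $\square$

### 4.2. Definition of $q$, the rescaled weight of a branch

Equip the energies with a probability measure equivalent to Lebesgue measure, independent of $T$. For almost every $(E,T)$, all the limits $\Gamma_v(E+i0)$ exist in $\mathbb C\setminus\{0\}$. Let $\xi_n(E)$ be the lower median of $\operatorname{Im}\Gamma(E+i/n)$ under $\mathbb P^\infty$, and set

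$$U_n(E,T)=\frac{\operatorname{Im}\Gamma(E+i/n)}{\xi_n(E)}\,\mathbf 1_{\{T\text{ infinite}\}}.$$

We need no information on the size of $\xi_n$, because (2) is invariant under scaling.

**Lemma 4.3.** *For almost every $E$, the sequence $(U_n)$ is tight in $(0,\infty)$ under $\mathbb P^\infty$.*

*Proof.* From any subsequence, extract one along which $\ell(s)=\lim\mathbb P(U_n>s)$ exists for all rational $s>0$. By (3), $U_n$ is at least $|\Gamma(E+i/n)|^2$ times its value at any child. Thus, for rational $\theta>0$,

$$\ell(\theta s)\ge1-\varphi(1-\ell(s))-\mathbb P\big(|\Gamma(E+i0)|^2\le\theta\big).$$

Let $s\to\infty$ or $s\to0$, and then $\theta\to0$. Both $\ell(\infty)$ and $\ell(0+)$ satisfy $x\ge1-\varphi(1-x)$, whose only solutions in $[0,\vartheta]$ are $0$ and $\vartheta$. The choice of the median gives $\ell(\infty)\le\vartheta/2\le\ell(0+)$. Hence $\ell(\infty)=0$ and $\ell(0+)=\vartheta$. $\square$

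By dominated convergence, the same tightness holds when $E$ is random. Along a subsequence, $\min(U_n,1)$ converges weakly-$*$ in $L^\infty$ of the product measure. Let $q(E,\mathfrak t)\in[0,1]$ be a Borel version of the limit, defined on all isomorphism classes of rooted trees. Tightness away from $0$ implies that $q>0$ almost everywhere on infinite trees.

Call a vertex $y\ne o$ *$\delta$-heavy* at $E$ if $|\psi_{E+i0}(y)|>\delta$ and $q(E,T_y)\ge\delta$.

**Proposition 4.4.** *For almost every $(E,T)$ and every $\delta>0$, the antichains of $\delta$-heavy vertices have bounded size.*

*Proof.* It suffices to treat a fixed $\delta$. Let $\mathcal D_k$ be the event that some heavy antichain has size $k$. Partition it into events $\mathcal D_{\mathfrak a}$, according to the first such antichain in a fixed enumeration. On $\mathcal D_{\mathfrak a}$, inequality (2) gives, for all large $n$,

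$$\frac1k\sum_{y\in\mathfrak a}\min\big(U_n(E,T_y),1\big)\le\min\Big(1,\frac{U_n(E,T)}{k\delta^2}\Big).$$

Given $y\in T$, the subtree $T_y$ has the law of $T$. By weak-$*$ convergence, the integral of the left side over $\mathcal D_{\mathfrak a}$ tends to that of $k^{-1}\sum_yq(E,T_y)$, which is at least $\delta\,\mathbb P(\mathcal D_{\mathfrak a})$. Sum over finitely many $\mathfrak a$, and then exhaust $\mathcal D_k$. We obtain

$$\delta\,\mathbb P(\mathcal D_k)\le\sup_n\mathbb E\min\big(1,U_n/(k\delta^2)\big).$$

By tightness, the right side tends to $0$ as $k\to\infty$. $\square$

Call $E$ *typical* for an infinite tree $\mathfrak t$ if the following hold:

- **(T1)** all the limits $\Gamma_v(E+i0)$ exist in $\mathbb C\setminus\{0\}$;
- **(T2)** $q(E,\mathfrak t_v)>0$ for every infinite vertex $v$;
- **(T3)** for every $\delta>0$, the $\delta$-heavy antichains have bounded size;
- **(T4)** if $E\in\Sigma$, then $\operatorname{Im}\Gamma(E+i0)>0$.

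Almost every energy is typical for almost every infinite $T$. Only (T4) remains to be checked. Take $E\in\Sigma\setminus\mathbb A$ for which (T1) holds almost surely. By (3), the event $\{\operatorname{Im}\Gamma(E+i0)>0\}$ holds at the root exactly when it holds at some child. Its probability is positive and solves $x=1-\varphi(1-x)$, so it equals $\vartheta$. As the event fails on finite trees, it coincides almost surely with survival.

### 4.3. The center of a singular energy

For a directed edge $e=(x,y)$, let $e^-=x$. Let $\mathbf T_e$ be the component of $y$ after deleting the edge, rooted at $y$, and let $\Gamma_e$ be its value at the root.

Call $E$ *resonant* if all the limits $\Gamma_e=\Gamma_e(E+i0)$ exist in $\mathbb C\setminus\{0\}$ and $\Gamma_{(x,y)}\Gamma_{(y,x)}=1$ on every edge. The relations $\Psi(y)=-\Gamma_{(x,y)}\Psi(x)$ then define a nowhere vanishing function $\Psi$, up to a constant factor.

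A *$\delta$-tripod* at $x$ is a triple of edges $e_1,e_2,e_3$ pointing away from $x$, such that the $\mathbf T_{e_i}$ lie in three different components of $\mathbf T\setminus\{x\}$ and $q(E,\mathbf T_{e_i})\ge\delta$. If there is a tripod for some $\delta>0$, let $\delta$ be the largest such value in $\{1,\frac12,\frac13,\dots\}$, and set

$$\mathsf w(x)=\sup_{\delta\text{-tripods at }x}\ \min_i|\Psi(e_i^-)|\in[0,\infty],\qquad\sup\emptyset=0.$$

Let $\mathcal S(\mathbf T)$ be the set of resonant energies for which a tripod exists and $\{\mathsf w>\varepsilon\}$ is finite for every $\varepsilon>0$. For $E\in\mathcal S(\mathbf T)$, the maximizers of $\mathsf w$ form a finite nonempty set $\mathsf C(E)$, the *center* of $E$. These objects are measurable, and they depend neither on the root nor on the normalization of $\Psi$.

The next step adapts to spectral projections a standard use of mass transport in percolation [BLPS99]. Mass transport was applied to spectral atoms of trees in [Sal20].

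**Proposition 4.5.** *Almost surely, every $\mu_y$ is purely atomic on $\mathcal S(\mathbf T)$.*

*Proof.* Let $f_x(E)=1/|\mathsf C(E)|$ if $E\in\mathcal S(\mathbf T)$ and $x\in\mathsf C(E)$, and $f_x(E)=0$ otherwise. Send mass $\int f_x\,d\mu_y$ from $x$ to $y$. Since $\sum_xf_x\le1$, the mass transport principle gives

$$\mathbb E\operatorname{Tr}f_o(A)=\mathbb E\sum_y\int f_o\,d\mu_y=\mathbb E\sum_x\int f_x\,d\mu_o\le1.$$

So almost surely $f_x(A)$ has finite trace for every $x$. The spectral projection of $A$ on $\{f_x\ge1/k\}$ then has finite rank, and its range is spanned by eigenvectors. These countably many sets cover $\mathcal S(\mathbf T)$. $\square$

**Proposition 4.6.** *Almost surely on survival, the singular part of $\mu_u$ is carried by $\mathbb A\cup(\mathcal S(\mathbf T)\setminus\Sigma)$.*

*Proof.* By Lemma 4.2, it suffices to consider a transcendental $E$ that is typical for all infinite children of $u$ and satisfies $|G_u(E+i\eta)|\to\infty$. Reroot $\mathbf T$ at $u$. Every branch pointing away from $u$ has a finite nonzero limit at $E$. This follows from (T1), or from transcendence when the branch is finite.

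Call $x$ *balanced* if $E+\sum_{y\sim x}\Gamma_{(x,y)}=0$, all these limits being finite. Since $G_u$ diverges, $u$ is balanced. Taking imaginary parts and using (T4), we get $E\notin\Sigma$.

If $x$ is balanced and $y$ is a child of $x$, then (1) gives

$$\Gamma_{(y,x)}=-\Big(E+\sum_{y'\sim x,\,y'\ne y}\Gamma_{(x,y')}\Big)^{-1}=\frac1{\Gamma_{(x,y)}}.$$

It follows that $E+\sum_{x'\sim y}\Gamma_{(y,x')}=\Gamma_{(y,x)}-1/\Gamma_{(x,y)}=0$, so $y$ is balanced. By induction, $E$ is resonant. Normalize $\Psi(u)=1$.

There are three disjoint infinite branches pointing away from $u$. By (T2), they form a $\delta$-tripod at their median vertex for some $\delta>0$. So $\mathsf w$ is defined.

Suppose that $\mathsf w(x)>\varepsilon$ for infinitely many $x$. Infinitely many of them lie in the subtree $\mathbf T_{x_0}$ of one infinite child $x_0$ of $u$. Each such $x$ has a tripod with $\min_i|\Psi(e_i^-)|>\varepsilon$, two of whose edges lie below distinct children of $x$. Their heads $y_1,y_2$ are incomparable, with last common ancestor $x$. The quantity $|\Psi(e_i^-)|$ equals $|\psi_{E+i0}(y_i)|$ computed in $\mathbf T_{x_0}$. Hence $y_1$ and $y_2$ are $\min(\delta,\varepsilon)$-heavy in that tree.

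By (T3) and Dilworth's theorem, the heavy vertices are covered by finitely many chains. The incomparable pairs taken from two given chains all have the same last common ancestor. So only finitely many $x$ can occur, a contradiction. Thus $E\in\mathcal S(\mathbf T)$. $\square$

*Proof of Theorem 2.1.* A finite tree has pure point spectrum, so assume that $\mathbf T$ is infinite. By Propositions 4.5 and 4.6, the singular part of $\mu_u$ is purely atomic and does not charge $\Sigma\setminus\mathbb A$. By (8), the same holds for $\mu_o$.

For almost every $E$, the limit $G_o(E+i0)$ is finite and nonzero, and

$$\operatorname{Im}G_o(E+i0)=|G_o(E+i0)|^2\sum_{x\sim o}\operatorname{Im}\Gamma_x(E+i0).$$

By Fubini's theorem, this vanishes for almost every $E\notin\Sigma$. By (T4), it is positive for almost every $E\in\Sigma$. This proves both assertions at the root. Unimodularity extends them to all vertices, and the vectors $\delta_x$ span $\ell^2(\mathbf T)$. $\square$

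## 5. Conclusion

For quantum percolation on Poisson and regular trees, the spectrum has no third phase between localization and extended states. The spectral type is therefore determined by the deterministic set $\Sigma$. The proof uses only the scale-invariant inequality (2) where one might expect sharp estimates on the resolvent. For the same reason it gives neither a description of $\Sigma$ nor a decay rate for the eigenvectors, and we leave these questions aside.

## Appendix A. Assumptions and quoted results

The assumptions are $1<c<\infty$ and $p_0>0$. Besides elementary facts on branching processes, we use the following.

1. **Self-adjointness** [BLS11, Sal20]. Almost surely, the adjacency operators of $\mathbf T$, of $T$ and of all their branches are essentially self-adjoint. Equation (1) holds on every branch, and $G_x=-(z+\sum_{y\sim x}\Gamma_{(x,y)})^{-1}$.

2. **Boundary values** [AW15]. The Stieltjes transform $G$ of a nonzero finite measure has a finite nonzero limit $G(E+i0)$ at almost every $E$. The absolutely continuous part has density $\pi^{-1}\operatorname{Im}G(E+i0)$. The singular part is carried by $\{E:\operatorname{Im}G(E+i\eta)\to\infty\}$.

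3. **Mass transport** [AL07]. For every nonnegative Borel function $F$ of doubly rooted trees, $\mathbb E\sum_xF(\mathbf T,o,x)=\mathbb E\sum_xF(\mathbf T,x,o)$. A property that holds almost surely at the root holds almost surely at every vertex.

4. **Dilworth's theorem.** A partially ordered set whose antichains have at most $k$ elements is a union of $k$ chains.

## Appendix B. Supplementary results on finite subtrees

*Proof of Lemma 3.2.* Take a path $v_1,\dots,v_{j+1}$, where $v_{j+1}$ is the root of a star. Give each $v_i$, $i\le j$, another $k_0-2$ leaves and one further child, which is either a leaf or the root of a star. This produces $2^j$ trees, each of probability at least $e^{-Cj}$.

As $z\to\infty$, a vertex with $k_0$ children has $\Gamma=-z^{-1}-k_0z^{-3}+O(z^{-5})$, while a leaf has $\Gamma=-z^{-1}$. If two of the trees first differ at $v_i$, their functions $Y_{v_i}$ differ by $\pm k_0z^{-3}+O(z^{-5})$. The same injective Möbius map sends $Y_{v_i}$ to $\Gamma_{v_1}$ in both trees, so the functions $\Gamma_{v_1}$ are distinct. $\square$

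*Proof of Lemma 3.7.* Let $f=\mathbb E[P_w;\mathcal D]$ and $f'=\mathbb E[P_{J_a(w)};\mathcal D]$, with $\operatorname{Im}a\ge0$. For real $a$, read $P_a$ as a Dirac mass. We have $f'(x)=x^{-2}(f*P_a)(-1/x)$. A change of variables and Young's inequality give, for real $\lambda,\lambda'$,

$$\|(\lambda x+\lambda')f'\|_2=\|(\lambda'x-\lambda)(f*P_a)\|_2\le\|(\lambda'(x+\operatorname{Re}a)-\lambda)f\|_2+|\lambda'|\sqrt{\operatorname{Im}a/2\pi}.$$

View an affine weight as a linear form on the projective line. One step then replaces the weight by its pullback under $J_{\operatorname{Re}a}$, at a bounded additive cost.

Now $\Gamma^S=J_{a_1}\circ\dots\circ J_{a_l}\circ J_0(Y)$, where $a_i$ is $z$ plus the values of the finite subtrees at the $i$-th vertex of the path to the fork. The $a_i$ are bounded on $\mathcal K$. Let $x_S$ be the image of $\infty$ under $J_{\operatorname{Re}a_1}\circ\dots\circ J_{\operatorname{Re}a_l}\circ J_0$. At $\eta=0$ it is the finite value $\Gamma_S(E)$ of the stem alone, or $0$ if the stem is empty. By compactness, it is bounded for $\eta\le\eta_0$.

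The pullback of the weight $1$ has bounded coefficients. The pullback of $x-x_S$ vanishes at $\infty$, so it is a bounded constant. This gives the two inequalities. $\square$

*Proof of Lemma 4.1.* We may assume that $B$ is bounded. Then $\mathcal V=\operatorname{Ran}\mathbf 1_B(A)$ is invariant under $A$, and $\mathcal O$ is the set of common zeros of its elements. Part 2 follows from $(A\phi)(x)=0$ for $\phi\in\mathcal V$.

For part 1, let $F$ be the finite set, $A_F$ its adjacency matrix, and $Q$ the characteristic polynomial of $A_F$. For $\phi\in\mathcal V$ we have $(A\phi)|_F=A_F(\phi|_F)$, so $Q(A)\phi$ vanishes on $F$. The roots of $Q$ are algebraic, so $Q(A)\mathcal V$ is dense in $\mathcal V$. Hence every element of $\mathcal V$ vanishes on $F$. $\square$
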